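\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newcommand{\df}{\operatorname{def}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}\par\smallskip\noindent}

\title{On the size of the coefficients needed for branching on general disjunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A branch-and-bound method may branch on any linear form with integer coefficients. It has been an open question whether, on systems of clauses, exponentially large coefficients give much smaller trees than small ones, that is, whether the Stabbing Planes proof system $\mathsf{SP}$ is stronger than its restriction $\mathsf{SP}^*$. We show that it is. We give explicit systems of $n^{O(1)}$ clauses that have trees with $n^{O(1)}$ nodes and coefficients at most $n^{O(1)}2^n$, whereas every branch-and-cut tree with coefficients at most $2^{n/10}$ has more than $2^{n/10}$ nodes.
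\end{abstract}

\section{Introduction}

Branching on a \emph{general disjunction}, $\pi^T\xi\le\pi_0$ or $\pi^T\xi\ge\pi_0+1$ with $(\pi,\pi_0)$ integral, is a basic operation in integer programming. The trees it produces are the proofs of the \emph{Stabbing Planes} system $\mathsf{SP}$ of Beame et al.\ \cite{BFI}, which simulates Chv\'atal--Gomory cutting plane proofs. This paper concerns the size of the entries of $\pi$. We take the input to be a system of clauses, so that it contains no large numbers itself.

Dadush and Tiwari \cite{DT} proved that entries of polynomial bit length always suffice. Fleming et al.\ \cite{FGI} studied the system $\mathsf{SP}^*$, in which the entries have quasipolynomial magnitude, and obtained lower bounds for it by a translation into cutting plane proofs. Gl\"aser and Pfetsch \cite{GP} obtained lower bounds for unrestricted trees by interpolation. Both methods also apply to cutting plane proofs with large coefficients, so neither gives a lower bound on an input that is easy for such proofs. The simulations in \cite[Figure 1]{FGI} leave the following question undecided.

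\begin{quote}
Can every tree for a system of clauses be replaced by a tree of comparable size with small coefficients? In other words, does $\mathsf{SP}^*$ simulate $\mathsf{SP}$, or at least cutting plane proofs?
\end{quote}

The corresponding question within cutting plane proofs goes back to Buss and Clote \cite{BC}. The closest published result we know is due to de Rezende et al.\ \cite{dR}, who separated large from small coefficients in cutting plane proofs whose length and memory are bounded simultaneously. It gives no bound on the size of trees.

We answer both parts of the question negatively. Our systems have size $n^{O(1)}$ and are refuted by $n^{O(1)}$ Chv\'atal--Gomory cuts with coefficients of $n+O(\log n)$ bits. With coefficients of $n/10$ bits, every tree has more than $2^{n/10}$ nodes, even if it may also use cuts such as lifted cover inequalities within the same bound. Thus shortening the coefficients by a constant factor already has an exponential cost. In this range the translation of \cite{FGI} is of no use, since it multiplies the size $S$ of a tree with coefficients up to $W$ by a factor exceeding $W^{\log S}$. We work on the tree directly.

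Our short refutation resembles the argument by which Chen and Dai \cite{CD} proved that sequential lifting is $\mathcal{NP}$-hard. Following an example of Gu \cite{Gu}, they bring variables into an inequality one at a time, so that a chain of easy steps turns unit coefficients into geometrically growing ones. The subset sums of these coefficients fill an interval. The inequality can therefore hold an arbitrary large integer, and rounding detects a change of one unit in it. They use this to encode a partition problem in a lifting step. We build one inequality that compares two $n$-bit numbers, with powers of two in place of Fibonacci numbers. The lower bound needs tools from monotone circuit complexity, which we credit where they appear.

Section \ref{sec-trees} fixes the model. Section \ref{sec-example} gives the example and its short refutation. Section \ref{sec-lower} proves the lower bound and ends with the main theorem. Logarithms are to base two, and $[m]=\{1,\ldots,m\}$.

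\section{Branching on general disjunctions}
\label{sec-trees}

Let $\xi_1,\ldots,\xi_N$ be binary variables. A \emph{literal} is $\xi_i$ or $1-\xi_i$, and a \emph{clause} states that a sum of literals of distinct variables is at least one. The input consists of clauses and the bounds $0\le\xi_i\le1$.

In a \emph{branch-and-cut tree}, every node has a list of constraints. The root has the input constraints, and a child has those of its parent and one more. There are two kinds of internal nodes.
\begin{itemize}
\item[(i)] \emph{Branching.} The two children receive $\pi^T\xi\le\pi_0$ and $\pi^T\xi\ge\pi_0+1$, where $\pi\in\mathbb{Z}^N$ and $\pi_0\in\mathbb{Z}$.
\item[(ii)] \emph{Cutting.} Two constraints of the node are chosen, possibly equal. The only child receives an integral inequality that holds at every binary point satisfying these two.
\end{itemize}
The constraints at a leaf must have no real solution. The \emph{size} of the tree is its number of nodes. Its \emph{weight} is the largest absolute value of a coefficient of a variable in any constraint. Right-hand sides are unrestricted, and so are the multipliers that certify infeasibility at the leaves.

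The trees without cutting nodes are the $\mathsf{SP}$ proofs. Rule (ii) admits every inequality valid for the knapsack set of a constraint. A Chv\'atal--Gomory (CG) cut is a branching in which one child is a leaf.

It will be convenient to remove the linear programs at the leaves. We do so by truncating the multipliers, much as Beimel and Weinreb \cite{BW} truncate the weights of a threshold function.

\begin{observation}\label{obs-leaf}
In a tree of weight at most $W$, where $W\ge1$, each leaf can be continued by a path of $O(N^2\log(2NW))$ cutting nodes, of weight at most $3(N+1)W$, whose last inequality is violated by every point.
\end{observation}
\begin{proof}
Write the constraints of the leaf as $L_i(\xi)\ge0$. By Farkas' lemma, $\sum_i\mu_iL_i$ is a negative constant for some $\mu\ge0$. We may take $\mu$ on an extreme ray of the cone of nonnegative vectors that cancel the linear parts. Then $\mu$ has at most $N+1$ nonzero entries, and by Cramer's rule we may assume that they are integers not exceeding $(NW)^N$.

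Put $E_j=\sum_i\lfloor\mu_i/2^j\rfloor L_i$. Since $\sum_i(\mu_i/2^j)L_i$ is constant, the variables have coefficients of absolute value at most $(N+1)W$ in $E_j$. We have $E_j=0$ for $j>N\log(NW)$, and $E_j$ is the sum of two copies of $E_{j+1}$ and at most $N+1$ of the $L_i$. Forming these sums one term at a time gives the path, which ends with $E_0\ge0$.
\end{proof}

\section{An example with exponential coefficients}
\label{sec-example}

From now on $n$ is sufficiently large, and
\[
Q=2^n,\qquad \ell=n^4,\qquad w=n^5,\qquad q=n^{100}.
\]
We have not tried to reduce these exponents. The set of \emph{vertices} is $V=[\ell]\times[w]$. The first coordinate of a vertex is its \emph{layer}, and $o=(1,1)$ is the \emph{origin}. If $v$ is in layer $h<\ell$ and $i\in[w]$, we write $v^{(i)}=(h+1,i)$.

Each vertex has a pointer $z(v)\in\Sigma:=\{0,\ldots,w\}$ and two numbers $a(v),b(v)\in\{0,\ldots,Q-1\}$, with binary digits $a_j(v),b_j(v)$ for $0\le j<n$. Its \emph{gap} is
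\[
\gamma(v)=b(v)-a(v)=\sum_{j=0}^{n-1}2^j\bigl(b_j(v)-a_j(v)\bigr).
\]
We impose three rules.
\begin{itemize}
\item[(R1)] $z(o)\ne0$ and $\gamma(o)=0$.
\item[(R2)] If $v$ is not in the last layer and $z(v)=i\ne0$, then $z(v^{(i)})\ne0$ and $\gamma(v^{(i)})=\gamma(v)$.
\item[(R3)] If $v$ is in the last layer, $z(v)=i\ne0$ and $j=i\bmod n$, then $a_j(v)=0$, $b_j(v)=1$, and $a_t(v)\le b_t(v)$ for all $t>j$.
\end{itemize}
The conclusion of (R3) holds for some $i$ if and only if $\gamma(v)\ge1$. The rules are contradictory, since the pointers carry the gap zero from $o$ to the last layer. They are a numerical variant of the coloured local search principle of Kraj\'{\i}\v{c}ek, Skelley and Thapen \cite{KST}; see also \cite{Th}.

We encode the pointers by the index construction of Raz and McKenzie \cite{RM}. For $v\in V$, $p\in[q]$ and $i\in\Sigma$, the variable $x_{v,p}$ says that $v$ reads cell $p$ of its table, and $y_{v,p,i}$ says that this cell contains $i$. We require
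\begin{equation}\label{c-choice}
\sum_{p\in[q]}x_{v,p}\ge1,\qquad \sum_{i\in\Sigma}y_{v,p,i}\ge1,
\end{equation}
and abbreviate $G_{v,p,i}=(1-x_{v,p})+(1-y_{v,p,i})$.

For every $v$ and every $u$ in the next layer, we introduce variables $e_0,\ldots,e_{n-1},c_1,\ldots,c_n$, whose dependence on $(v,u)$ we suppress. With $c_0=0$, they satisfy
\begin{equation}\label{c-add}
a_j(v)+e_j+c_j=a_j(u)+2c_{j+1},\qquad 0\le j<n.
\end{equation}
Each of these equations is entered as the clauses that exclude its violating binary assignments. For given $a(v)$ and $a(u)$ they have exactly one binary solution, and they imply
\begin{equation}\label{diff}
a(u)-a(v)=\sum_{j=0}^{n-1}2^je_j-Qc_n.
\end{equation}
Thus $(e_0,\ldots,e_{n-1},c_n)$ and $a(u)-a(v)$ determine each other. Variables $e'_j,c'_j$ do the same for $b$.

The rules become the following constraints, for all $p,p'\in[q]$ and $i\in[w]$:
\begin{align}
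&G_{o,p,0}\ge1,\qquad a_t(o)=b_t(o)\quad(0\le t<n);\label{c1}\\
&G_{v,p,i}+G_{u,p',0}\ge1,\qquad G_{v,p,i}\ge|c_n-c'_n|,\qquad G_{v,p,i}\ge|e_t-e'_t|\quad(0\le t<n);\label{c2}\\
&G_{v,p,i}\ge a_j(v),\qquad G_{v,p,i}\ge1-b_j(v),\qquad G_{v,p,i}\ge a_t(v)-b_t(v)\quad(j<t<n).\label{c3}
\end{align}
In \eqref{c2}, $v$ is not in the last layer and $u=v^{(i)}$. In \eqref{c3}, $v$ is in the last layer and $j=i\bmod n$. Each of these constraints is one or two clauses. Let $P_n$ be the whole system. It has $n^{O(1)}$ variables and clauses.

The next lemma produces the large coefficients. As in the lifting chain of \cite{CD,Gu}, the variables enter in sequence and the coefficients grow geometrically. Closing the remaining difference one binary digit at a time is also the method of Eisenbrand and Schulz \cite{ES}.

\begin{lemma}\label{lem-digits}
Let $u\in V$, let $M$ be a positive integer, and let $K$ be $Q$ times a nonnegative integer combination of literals. Let $\eta_1,\ldots,\eta_m$ be variables. From the bounds, $\sum_i\eta_i\ge1$ and
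\begin{equation}\label{premise}
\gamma(u)+K+M(1-\eta_i)\ge1,\qquad i\in[m],
\end{equation}
one can derive $\gamma(u)+K\ge1$ by $O(nm)$ CG cuts.
\end{lemma}
\begin{proof}
First let $H$ be an integral affine function for which we have $H\ge-1$ and $H+M(1-\eta_i)\ge0$ for all $i$. Adding $M-1$ times the former to the latter gives $M(H+1-\eta_i)\ge1-M$, which rounds to $H+1\ge\eta_i$. Summing over $i$ gives $m(H+1)\ge1$, which rounds to $H\ge0$.

Now put
\[
H_j=\sum_{t=j}^{n-1}2^{t-j}\bigl(b_t(u)-a_t(u)\bigr)+K/2^j,\qquad 0\le j\le n.
\]
The bounds imply $H_n\ge0$. Suppose that we have $H_{j+1}\ge0$. Then $H_j=2H_{j+1}+b_j(u)-a_j(u)\ge-1$. The bounds also give $H_0\le2^jH_j+2^j-1$. Hence \eqref{premise} implies $2^j(H_j+M(1-\eta_i))\ge1-2^j$, which rounds to $H_j+M(1-\eta_i)\ge0$. The first paragraph yields $H_j\ge0$. Once we reach $H_0\ge0$, a last application with $H=H_0-1$ gives $H_0\ge1$.
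\end{proof}

\begin{lemma}\label{lem-upper}
The system $P_n$ is refuted by $n^{O(1)}$ CG cuts in which the variables have coefficients of absolute value at most $n^42^{n+1}$.
\end{lemma}
\begin{proof}
Each equation \eqref{c-add} has at most five variables. By the finiteness of the Chv\'atal rank \cite{Ch}, it follows from its clauses by $O(1)$ cuts with coefficients $O(1)$. So we may use \eqref{diff} and its counterpart for $b$. Put $M_h=(2(\ell-h)+1)Q$. By downward induction on $h$ we derive
\begin{equation}\label{key}
\gamma(v)+M_hG_{v,p,i}\ge1\qquad\text{for $v$ in layer $h$, $p\in[q]$, $i\in[w]$}.
\end{equation}
Fix $v,p,i$ and write $G=G_{v,p,i}$. If $h=\ell$, then \eqref{c3} gives
\[
\gamma(v)\ge-(Q-2^{j+1})G+2^j(1-2G)-(2^j-1)=1-QG.
\]
If $h<\ell$, let $u=v^{(i)}$ and $M=M_{h+1}$. For all $p'\in[q]$ and $i'\in\Sigma$ we have
\[
\gamma(u)+MG+M(1-x_{u,p'})+M(1-y_{u,p',i'})\ge1.
\]
For $i'\ne0$ this follows from the induction hypothesis, and for $i'=0$ from \eqref{c2} and $\gamma(u)\ge1-Q$. Apply Lemma \ref{lem-digits} to the variables $y_{u,p',i'}$ for each $p'$, and then to the variables $x_{u,p'}$. We obtain $\gamma(u)+MG\ge1$. By \eqref{diff} and \eqref{c2}, $\gamma(u)-\gamma(v)\le2QG$, and \eqref{key} follows.

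Finally, the same applications of Lemma \ref{lem-digits} with $u=o$, $M=M_1$, $G=0$, and \eqref{c1} in place of \eqref{c2}, give $\gamma(o)\ge1$. This contradicts \eqref{c1}. No variable has a coefficient larger than $M_1<n^42^{n+1}$ in absolute value in any of the cuts.
\end{proof}

\section{Exponential size of trees with smaller coefficients}
\label{sec-lower}

In this section we show that $P_n$ has no small tree of weight $2^{n/10}$. Inequality \eqref{key} distinguishes a zero gap from a positive gap at every value of $a(v)$. An inequality with smaller coefficients can do so at only a small fraction of the values, and we shall delete these values as we move down the tree.

We need two facts about large subsets of product sets. Let $\Gamma$ and $\Lambda$ be finite sets, and let $Z\subseteq\Gamma^\Lambda$ be a nonempty set whose elements agree on $T\subseteq\Lambda$. Its \emph{deficiency} is
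\[
\df_T(Z)=\log\bigl(|\Gamma|^{|\Lambda\setminus T|}/|Z|\bigr)\ge0.
\]
We call $Z$ \emph{$\theta$-spread outside $T$} if every assignment to a set $J\subseteq\Lambda\setminus T$ is extended by at most $(\theta/|\Gamma|)^{|J|}|Z|$ elements of $Z$. A subset containing at least half of such a set is $2\theta$-spread, and its deficiency is larger by at most one. The first fact is the density restoration argument of \cite{GLM,GPW}.

\begin{lemma}\label{lem-restore}
For $Z$ as above and $\theta\ge2$, there is an assignment to some $J\subseteq\Lambda\setminus T$ whose set $Z'$ of extensions in $Z$ is $\theta$-spread outside $T\cup J$ and satisfies $|Z'|\ge(\theta/|\Gamma|)^{|J|}|Z|$. Moreover, $|J|+\df_{T\cup J}(Z')\le\df_T(Z)$.
\end{lemma}
\begin{proof}
The empty assignment satisfies the size bound. Choose an assignment that satisfies it with $J$ maximal. A failure of spreadness would extend this assignment to a larger one satisfying the bound. The last assertion follows by taking logarithms.
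\end{proof}

Set $\lambda=n^{50}$. For a table $y\in\Sigma^{V\times[q]}$ and $\alpha\in[q]^J$ with $J\subseteq V$, define $y[\alpha]\in\Sigma^J$ by $y[\alpha](v)=y(v,\alpha(v))$. We shall use the estimate
\begin{equation}\label{count}
\bigl|\{(J,\alpha,\tau):|J|\le j,\ \alpha\in[q]^J,\ \tau\in\Sigma^J\}\bigr|\le(1+|V|q|\Sigma|)^j\le n^{115j}.
\end{equation}
The second fact is a version of the full range lemma of \cite{GGKS,LMM}. We prove it in the form we need.

\begin{lemma}\label{lem-range}
Let $X\subseteq[q]^V$ be $2\lambda$-spread outside $I$, and let $Y\subseteq\Sigma^{V\times[q]}$ have $\df_\varnothing(Y)\le n^4$. Then there is an $x\in X$ such that every map $V\setminus I\to\Sigma$ is a restriction of $y[x]$ for some $y\in Y$.
\end{lemma}
\begin{proof}
Suppose that each $x\in X$ misses a map $z_x$. Take $x$ uniformly from $X$ and $y$ uniformly from all tables. For $v\notin I$, let $\phi_v(x,y)$ be $|\Sigma|-1$ if $y(v,x(v))=z_x(v)$, and $-1$ otherwise. For fixed $x$ this depends on one cell of $y$ and has mean zero. Put
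\[
\Phi(y)=\mathbb{E}_x\prod_{v\notin I}(1+\phi_v(x,y))-1=\mathbb{E}_x\sum_{\varnothing\ne J\subseteq V\setminus I}\ \prod_{v\in J}\phi_v(x,y).
\]
Then $\Phi=-1$ on $Y$. With $r=2n^4$, it follows that $\mathbb{E}_y\Phi^r\ge2^{-n^4}$.

Expand $\Phi^r$ with independent copies $x^1,\ldots,x^r$ of $x$. Each term is indexed by a set of $j\ge r$ pairs $(t,v)\in[r]\times(V\setminus I)$, and there are at most $(r|V|)^j$ such sets. For fixed $x^1,\ldots,x^r$, the mean of a term over $y$ has absolute value at most $|\Sigma|^j$. It is zero unless every cell $(v,x^t(v))$ that occurs in the term occurs at least twice. In that event, at least $j/2$ of the pairs $(t,v)$ satisfy $x^t(v)=x^{t'}(v)$ for some $t'<t$. There are at most $r^j$ ways to select these pairs and their indices $t'$. Exposing $x^1,\ldots,x^r$ in order and using spreadness, each selection is realized with probability at most $(2\lambda/q)^{j/2}$. Therefore
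\[
\mathbb{E}_y\Phi^r\le\sum_{j\ge r}\Bigl(r^2|V||\Sigma|\sqrt{2\lambda/q}\Bigr)^j\le\sum_{j\ge r}(12n^{-3})^j<2^{-n^4},
\]
a contradiction.
\end{proof}

Next, we describe the binary points on which the tree will be tested. Let $\Omega=\{0,\ldots,Q-1\}^V$. A \emph{row} is an element $(x,a)$ of $[q]^V\times\Omega$, and a \emph{column} is an element $(y,b)$ of $\Sigma^{V\times[q]}\times\Omega$. A row determines the variables $x_{v,p},a_j(v),e_j,c_j$, and a column determines all the others. Together they give a binary point that satisfies \eqref{c-choice} and both copies of \eqref{c-add}, and whose pointers are $z=y[x]$.

A \emph{pattern} is a map $\sigma:I\to\Sigma$ with $I\subseteq V$. It has an \emph{arc} from $v$ to $v^{(\sigma(v))}$ whenever $v\in I$ is not in the last layer and $\sigma(v)\ne0$. Its set $U(\sigma)$ of \emph{active} vertices consists of $o$, the vertices with a nonzero value, and the heads of the arcs. Given a set $F\subseteq V$ of \emph{forbidden} vertices, we say that $(a,b)\in\Omega^2$ is \emph{consistent} with $\sigma$ if
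\begin{itemize}
\item[(P1)] no active vertex is forbidden or has the value $0$ under $\sigma$;
\item[(P2)] $\gamma(o)=0$, every active vertex has $0\le\gamma(v)\le Q/2$, and the ends of each arc have equal gaps;
\item[(P3)] rule (R3), with $\sigma$ in place of $z$, holds at all vertices of $I$ in the last layer.
\end{itemize}
We say that $(a,b)$ \emph{fits} $\sigma$ if, in addition,
\begin{itemize}
\item[(P4)] every active vertex with gap zero is connected to $o$ by arcs, directions being ignored.
\end{itemize}
These conditions involve $a$ and $b$ only on $U(\sigma)$. Consistency is preserved when $\sigma$ is restricted or $F$ is made smaller. Condition (P4) may be lost under restriction.

A \emph{frame} $\cR$ consists of a pattern $\sigma:I\to\Sigma$, a map $\alpha\in[q]^I$, a forbidden set $F$, and nonempty sets
\[
A,B\subseteq\Omega,\qquad X^a\subseteq[q]^V\ \ (a\in A),\qquad Y^b\subseteq\Sigma^{V\times[q]}\ \ (b\in B).
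\]
Writing $U=U(\sigma)$, we require that
\begin{itemize}
\item the elements of $A$ agree on $U\cup F$, those of $B$ agree on $U$, and all pairs in $A\times B$ fit $\sigma$;
\item every $x\in X^a$ extends $\alpha$, and every $y\in Y^b$ has $y[\alpha]=\sigma$.
\end{itemize}
The rows of the frame are the $(x,a)$ with $a\in A$ and $x\in X^a$. Its columns are defined likewise, and its \emph{points} are given by one of its rows and one of its columns. A \emph{subframe} is a frame whose pattern extends $\sigma$, whose forbidden set contains $F$, and whose rows and columns belong to $\cR$. The frame has \emph{order} $d$ if, for all $a\in A$ and $b\in B$,
\begin{equation}\label{order}
\begin{gathered}
\df_I(X^a)\le dn,\qquad |I|\le dn^2,\qquad |F|\le dn^4,\\
\df_{U\cup F}(A),\ \df_U(B),\ \df_\varnothing(Y^b)\le dn^3.
\end{gathered}
\end{equation}
It is \emph{$\theta$-spread} if every $X^a$ is $\theta$-spread outside $I$. It is \emph{strong} if it is $2$-spread and $A$ is $2$-spread outside $U\cup F$.

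The following lemma extends the pattern of a frame to a small set of vertices chosen by the row.

\begin{lemma}\label{lem-extend}
Let $\cR$ be a $2\lambda$-spread frame of order $d\le n/2$. Assign to each row a set $J(x,a)\subseteq V\setminus I$ of at most $n^2$ vertices. Then there exist $J\subseteq V\setminus I$, $\alpha'\in[q]^J$, an extension $\sigma'$ of $\sigma$ to $I\cup J$, and nonempty sets $A'\subseteq A$, $B'\subseteq B$ such that, with $U'=U(\sigma')$,
\begin{itemize}
\item[(i)] the elements of $A'$ agree on $U'$, so do those of $B'$, and all pairs in $A'\times B'$ fit $\sigma'$;
\item[(ii)] $\df_{U'\cup F}(A')$ and $\df_{U'}(B')$ are at most $(d+1)n^3$;
\item[(iii)] for each $a\in A'$, some $x\in X^a$ extends $\alpha'$ and has $J(x,a)=J$;
\item[(iv)] for each $b\in B'$, some $y\in Y^b$ has $y[\alpha']=\sigma'|_J$.
\end{itemize}
\end{lemma}
\begin{proof}
For each $(J,\alpha')$, let $A_{J,\alpha'}$ be the set of $a\in A$ with the property in (iii). Let $B_{J,\alpha'}$ be the set of $b\in B$ with $\{y[\alpha']:y\in Y^b\}=\Sigma^J$. By Lemma \ref{lem-range}, the products $A_{J,\alpha'}\times B_{J,\alpha'}$ cover $A\times B$. By \eqref{count}, one of them, say $A'\times B'$, contains at least a fraction $n^{-115n^2}$ of $A\times B$. Passing to it raises each deficiency by at most $115n^2\log n$. Now (iii) and (iv) hold for any choice of $\sigma'$ and any subsets of $A'$ and $B'$.

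Start with $\sigma'=\sigma$ and give values to the vertices $v\in J$ one at a time. We maintain (i) and raise each deficiency by at most one per vertex. This proves (ii), and it keeps both deficiencies below $n^4$ throughout. There are three cases.
\begin{itemize}
\item[(a)] $v$ is not active. Set $\sigma'(v)=0$.
\item[(b)] $v$ is active and lies in the last layer. There are at most $|I\cup J|\le n^3<\ell-1$ arcs, so $v$ is not connected to $o$. By (P2) and (P4), $\gamma(v)\ge1$. Choose $\sigma'(v)\ne0$ satisfying (R3).
\item[(c)] $v$ is active and lies in an earlier layer. Take $a$ uniformly from $A'$. Subadditivity of the entropy $\mathrm{H}$ gives $\sum_{u\notin U'\cup F}(n-\mathrm{H}(a(u)))\le n^4$. By Pinsker's inequality, at most $32n^4$ of these $a(u)$ have total variation distance more than $1/8$ from the uniform distribution. The same holds for $B'$. Since $|F|\le w/2$ and $|U'\cup I\cup J|=O(n^3)$, some $u=v^{(i)}$ outside $F\cup U'\cup I\cup J$ is exceptional for neither set.

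Fewer than $Q/4$ values of $a(u)$ have probability below $1/(2Q)$, and likewise for $b(u)$. At least $Q/2$ integers $t$ satisfy $0\le t\le t+\gamma(v)<Q$. For one of them, the events $a(u)=t$ and $b(u)=t+\gamma(v)$ both have probability at least $1/(2Q)$. Restrict $A'$ and $B'$ to these events and set $\sigma'(v)=i$. The only new active vertex is $u$. It is joined to $v$, has the same gap, and will receive no value. Hence (P1)--(P4) are preserved.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem-strong}
Every $\lambda$-spread frame of order $d\le n/2-1$ has a strong subframe of order $d+2$.
\end{lemma}
\begin{proof}
For each $a$, apply Lemma \ref{lem-restore} with $\theta=2$ to $X^a$, split off the resulting \emph{piece}, and repeat on the remainder while at least half of $X^a$ remains. Each piece is constant on $I\cup J$ for a set $J$ with $|J|\le dn+1\le n^2$. Outside $I\cup J$ it is $2$-spread and has deficiency at most $dn+1$. Put $J(x,a)=J$ for $x$ in the piece, and discard the final remainder.

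For each $b$, consider the \emph{classes} $\{y\in Y^b:y[\alpha']=\tau\}$, where $\alpha'\in[q]^J$, $\tau\in\Sigma^J$ and $|J|\le n^2$. Discard all classes smaller than $2^{-n^3}|Y^b|$. By \eqref{count}, at least half of $Y^b$ remains.

What is left is a $2\lambda$-spread frame of order $d+1$. Apply Lemma \ref{lem-extend} to it. For $a\in A'$, replace $X^a$ by the piece containing the $x$ given by (iii). For $b\in B'$, replace $Y^b$ by its original class for $(\alpha',\sigma'|_J)$. By (iv) this class was not discarded, so its deficiency is at most $(d+1)n^3$. Finally, apply Lemma \ref{lem-restore} to $A'$ with $\theta=2$ and $T=U'\cup F$. It fixes at most $(d+2)n^3\le n^4$ further vertices. None of them is active, and we add them to $F$. With the pattern $\sigma'$ and the map $\alpha\cup\alpha'$, this is the required subframe.
\end{proof}

Put
\[
k=\left\lfloor\frac{n}{4\log(\lambda/2)}\right\rfloor,\qquad\text{so that}\qquad 2\le k\le\frac{n}{196\log n}.
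\]
An inequality is \emph{tame} on a frame if each row $(x,a)$ has a set $J(x,a)\subseteq V\setminus I$ of at most $k$ vertices with the following property. Whenever this row and a column $(y,b)$ of the frame violate the inequality, $(a,b)$ is not consistent with the restriction of $y[x]$ to $I\cup J(x,a)$. These sets play the part of the fences of Haken and Cook \cite{HC}. An inequality that is tame on a frame is tame on every subframe.

\begin{observation}\label{obs-two}
If two inequalities are tame on a $2\lambda$-spread frame of order at most $n/2$, then some point of the frame satisfies both.
\end{observation}
\begin{proof}
Apply Lemma \ref{lem-extend}, giving each row the union of its two sets. Take $a\in A'$ and $b\in B'$, with $x$ and $y$ as in (iii) and (iv). The restriction of $y[x]$ to $I\cup J$ is $\sigma'$, and $(a,b)$ is consistent with every restriction of $\sigma'$. So neither inequality is violated.
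\end{proof}

A \emph{trimming} of $\cR$ with \emph{loss} $\varepsilon<1$ is a subframe with the same $\sigma,\alpha,F$ that keeps at least a fraction $1-\varepsilon$ of $A$, of $B$, and of $X^a$ and $Y^b$ for each $a$ and $b$ that it keeps. Deleting a few rows and columns for each line of a proof is the method of Garg et al.\ \cite{GGKS}. The deletion in Step 4 below is the one that distinguishes small coefficients from large ones.

\begin{lemma}\label{lem-main}
Let $\cR$ be a strong frame of order $d$, and let $\widetilde\cR$ be a trimming of it with loss $\varepsilon\le1/2$. Consider an inequality $f(x,a)+g(y,b)\ge0$ in which $f$ takes at most $2^{n/9}$ values. At least one of the following holds.
\begin{itemize}
\item[(i)] $\widetilde\cR$ has a $\lambda$-spread subframe of order $d+1$ all of whose points violate the inequality.
\item[(ii)] The inequality is tame on a subframe of $\widetilde\cR$ that is a trimming of $\cR$ with loss $\varepsilon+2^{-n/8}$.
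\end{itemize}
\end{lemma}
\begin{proof}
A tilde denotes the sets of $\widetilde\cR$. We assume that (i) fails. In four steps we mark elements of these sets, and at the end we delete the marked elements.

\step{Step 1. Splitting the rows into pieces}
Fix $a\in\widetilde A$ and a value $s$ of $f$. Apply Lemma \ref{lem-restore} with $\theta=\lambda$ repeatedly to split pieces off $\{x\in\widetilde X^a:f(x,a)=s\}$, as long as at least $2^{-n/4}|X^a|$ elements remain. A piece obtained from the assignment $\alpha'\in[q]^J$ receives the label $(s,J,\alpha')$. Outside $I\cup J$ it is $\lambda$-spread and has deficiency at most $dn+n/4$.

The size of this piece is at least $(\lambda/q)^{|J|}2^{-n/4}|X^a|$. Since $X^a$ is $2$-spread, it is also at most $(2/q)^{|J|}|X^a|$. Hence $|J|\le k$. Mark the elements that lie in no piece. Over all $s$, they form at most a fraction $2^{n/9-n/4}\le2^{-n/8}$ of $X^a$.

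\step{Step 2. Marking small sets of tables}
A \emph{state} is a tuple $\omega=(s,J,\alpha',\tau)$, where $s$ is a value of $f$, $J\subseteq V\setminus I$, $|J|\le k$, $\alpha'\in[q]^J$ and $\tau\in\Sigma^J$. By \eqref{count}, the number of states is at most
\begin{equation}\label{states}
2^{n/9}n^{115k}\le2^{n/9+115n/196}\le2^{0.7n}.
\end{equation}
For $b\in\widetilde B$, put
\[
Y^b_\omega=\{y\in\widetilde Y^b:s+g(y,b)<0,\ y[\alpha']=\tau\}.
\]
Let $A_\omega$ be the set of $a\in\widetilde A$ that have a piece labelled $(s,J,\alpha')$. Let $B_\omega$ be the set of $b\in\widetilde B$ with $|Y^b_\omega|\ge2^{-n}|Y^b|$. Whenever $b\notin B_\omega$, mark the elements of $Y^b_\omega$. This marks at most a fraction $2^{-0.3n}$ of each $Y^b$.

\step{Step 3. Excluding fitting pairs}
Let $\sigma_\omega=\sigma\cup\tau$ and $D_\omega=U(\sigma_\omega)\setminus U$. Then $|D_\omega|\le2k$. If $D_\omega$ meets $F$, no pair is consistent with $\sigma_\omega$, and we omit $\omega$ from Steps 3 and 4.

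Divide $A_\omega$ into classes according to the values on $D_\omega$. Mark the classes smaller than $2^{-n}Q^{-|D_\omega|}|A|$, and let $A^*_\omega$ be the union of the other classes. Define $B^*_\omega$ in the same way, with $|B|$ in place of $|A|$. Over all states, this marks at most a fraction $2^{-0.3n}$ of $A$ and of $B$.

No pair in $A^*_\omega\times B^*_\omega$ fits $\sigma_\omega$. Indeed, if one did, we could form a frame from its two classes, the pattern $\sigma_\omega$, the map $\alpha\cup\alpha'$, the set $F$, the pieces labelled $(s,J,\alpha')$, and the sets $Y^b_\omega$. Each deficiency would exceed its bound in \eqref{order} by at most $n$, and $|I|$ would grow by at most $k$. This frame would satisfy (i).

\step{Step 4. Excluding consistent pairs by a shift}
Mark every $a\in A^*_\omega$ for which some $b\in B^*_\omega$ makes $(a,b)$ consistent with $\sigma_\omega$. To count these elements, choose such a partner $b$ for each of them. Let $C$ be the set of active vertices of $\sigma_\omega$ that have gap zero and are not connected to $o$. By Step 3, $C\ne\varnothing$. Since $(a,b)$ fits $\sigma$, we have $C\subseteq D_\omega$. By (P2), $C$ is a union of connected components. By (P3), it contains no vertex of the last layer with a nonzero value.

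Fix $\omega$ and $C$, and let $Z\subseteq\{0,\ldots,Q-1\}^{D_\omega}$ be the set of restrictions of the corresponding elements $a$. Write $\mathbf{1}_C$ for the indicator vector of $C$. We claim that no two elements of $Z$ differ by $t\mathbf{1}_C$ with $1\le t\le Q/2$. Otherwise there are $a,a'\in A^*_\omega$ with $a'=a-t\mathbf{1}_C$ on $U(\sigma_\omega)$, where $a$ and its partner $b$ give the set $C$. The pair $(a',b)$ has gap $t$ on $C$ and the same numbers as $(a,b)$ at all other active vertices. It therefore fits $\sigma_\omega$, contrary to Step 3.

By the claim, each line in direction $\mathbf{1}_C$ contains at most two elements of $Z$. At most $|C|Q^{|D_\omega|-1}$ such lines meet $\{0,\ldots,Q-1\}^{D_\omega}$, because the lowest point of each has a zero coordinate in $C$. Thus $|Z|\le4kQ^{|D_\omega|-1}$. Since $A$ is $2$-spread outside $U\cup F$, the fraction of $A$ whose restriction lies in $Z$ is at most
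\[
|Z|(2/Q)^{|D_\omega|}\le4k\,2^{2k}/Q.
\]
Summing over at most $2^{2k}$ sets $C$ and over the states in \eqref{states}, this step marks at most a fraction $4k\,2^{4k}2^{-0.3n}$ of $A$. As $k=o(n)$, Steps 3 and 4 together mark less than a fraction $2^{-n/8}$.

\medskip
Now delete all marked elements. This gives a trimming with the loss stated in (ii). A remaining row $(x,a)$ lies in a piece with some label $(s,J,\alpha')$, and we set $J(x,a)=J$. Suppose that this row and a remaining column $(y,b)$ violate the inequality, and let $\omega=(s,J,\alpha',y[\alpha'])$. The restriction of $y[x]$ to $I\cup J$ is $\sigma_\omega$. We have $a\in A_\omega$, and since $y\in Y^b_\omega$ was not marked, $b\in B_\omega$. If $D_\omega$ meets $F$, then $(a,b)$ is not consistent with $\sigma_\omega$. Otherwise $a\in A^*_\omega$ and $b\in B^*_\omega$ by Step 3, and the pair is not consistent because $a$ was not marked in Step 4. So the inequality is tame.
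\end{proof}

We can now prove the main result. The plan is to walk down the tree while keeping every constraint of the current node tame. A move into the larger subtree costs a small trimming. A move into the smaller subtree raises the order of the frame, but there are only logarithmically many such moves. The two subtrees are also treated unequally in \cite{FGI,GP}. Here Lemma \ref{lem-strong} lets us start afresh after each move into the smaller one, so the costs of these moves do not multiply.

\begin{theorem}\label{thm}
For all sufficiently large $n$, the system $P_n$ of $n^{O(1)}$ clauses has the following properties.
\begin{itemize}
\item[(a)] It has a tree of size $n^{O(1)}$ and weight at most $n^42^{n+1}$ that uses only branching. Every branching in this tree is a CG cut.
\item[(b)] Every branch-and-cut tree for it of weight at most $2^{n/10}$ has size greater than $2^{n/10}$.
\end{itemize}
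\end{theorem}
\begin{proof}
Part (a) is Lemma \ref{lem-upper}. For (b), suppose that some tree has both size and weight at most $2^{n/10}$. Continue its leaves as in Observation \ref{obs-leaf}. Since $N=n^{O(1)}$, the new tree has depth at most $2^{n/9}$, and it has at most $2^{n/10}$ leaves. Each of its inequalities can be written as $f(x,a)+g(y,b)\ge0$, where $f$ collects the variables determined by the row. The function $f$ takes at most $6N(N+1)2^{n/10}+1\le2^{n/9}$ values.

We walk down from the root and maintain a strong frame $\cR$ and a trimming $\widetilde\cR$ of it, such that all constraints of the current node are tame on $\widetilde\cR$. After $t$ moves the loss will be at most $t2^{-n/8}\le1/2$. Some moves will be called \emph{light}, and after $m$ of them $\cR$ will have order $3m$. A light move at least halves the number of leaves below the current node, so $m\le n/10$. All orders that occur are therefore small enough for Lemma \ref{lem-strong} and Observation \ref{obs-two}.

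\step{Step 1. The root}
Take $I=F=\varnothing$ and $A=B=\{a\in\Omega:a(o)=0\}$, and let every $X^a$ and $Y^b$ be the full product set. This is a strong frame of order zero, and we put $\widetilde\cR=\cR$. Its points never violate the bounds, \eqref{c-choice}, or the clauses for either copy of \eqref{c-add}. A violation of a clause in \eqref{c1}, \eqref{c2} or \eqref{c3} makes the restriction of $y[x]$ to $\{o\}$, $\{v,u\}$ or $\{v\}$, respectively, inconsistent with $(a,b)$. Since $k\ge2$, all input constraints are tame.

\step{Step 2. A branching node}
Choose a child with at least half of the leaves below the node, and apply Lemma \ref{lem-main} to its new inequality. If (ii) holds, move to this child with the new trimming.

Otherwise (i) gives a $\lambda$-spread subframe of order $3m+1$ whose points all violate that inequality. These points are integral, so they all satisfy the new inequality of the other child, which is therefore tame on the subframe. The earlier constraints remain tame. By Lemma \ref{lem-strong}, this subframe has a strong subframe of order $3m+3$. Take it as both $\cR$ and $\widetilde\cR$, and make a light move to the other child.

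\step{Step 3. A cutting node}
Apply Lemma \ref{lem-main} to the cut. If (i) held, every point of the resulting subframe would violate one of the two constraints from which the cut was obtained. Both are tame there, so this contradicts Observation \ref{obs-two}. Hence (ii) holds, and we move to the child with the new trimming.

\step{Step 4. The leaf}
The walk ends at a node with a constraint that every point violates. This constraint is tame on $\widetilde\cR$. Since the loss is at most $1/2$, $\widetilde\cR$ is a $4$-spread frame of order $3m+1$. By Observation \ref{obs-two}, one of its points satisfies the constraint. This contradiction proves (b).
\end{proof}

Every quasipolynomial in the size of $P_n$ is eventually smaller than $2^{n/10}$. So $P_n$ has polynomial-size refutations in $\mathsf{SP}$, and even by cutting planes, while its $\mathsf{SP}^*$ refutations have size $2^{\Omega(n)}$. This settles the question in the introduction.

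\end{document}
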